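\documentclass[12pt,english]{smfart}

\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\smat}[1]{\left( \begin{smallmatrix} #1 \end{smallmatrix} \right)}


\title[Noetherianity for representations of $\GL_2(\Qp)$]
{Noetherianity for smooth integral representations of $\GL_2(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that finitely generated smooth representations of $\GL_2(\Qp)$ are noetherian over any commutative noetherian ring, for instance $\ZZ$ or $\Zp$. For $\GL_2$ of any local field of residue characteristic $p$, we show that their $p$-power torsion is finitely generated.
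\end{abstract}

\maketitle

\setlength{\baselineskip}{18pt}

\section*{Introduction}

Let $F$ be a nonarchimedean local field of residue characteristic $p$, and let $R$ be a commutative noetherian ring. Representations are smooth and $R$-linear, unless stated otherwise. A representation is called noetherian if all of its subrepresentations are finitely generated. A basic finiteness problem asks whether the finitely generated representations of a reductive group over $F$ are noetherian.

If $p$ is invertible in $R$, the answer is yes. This is due to Bernstein \cite{B84} for $R=\mathbf{C}$, to Dat \cite{D09} for $\GL_n$, and to Dat, Helm, Kurinczuk and Moss \cite{DHKM} in general. At the prime $p$, Dotto, Emerton and Gee \cite{DEG} obtain a positive answer for $\GL_2(\Qp)$, for $p$-power torsion representations with a central character over the integers of a finite extension of $\Qp$. For $\GL_2$ of a proper finite extension of $\Qp$, the answer modulo $p$ is no, by Schraen \cite{S15} and Wu \cite{W21}. To our knowledge, the problem for $\GL_2(\Qp)$ has remained open when $p$ is neither invertible nor nilpotent, and already for $R=\ZZ$ or $\Zp$. We solve it for all $R$ and all $p$.

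\begin{enonce*}{Theorem A}
If $R$ is a commutative noetherian ring, then every finitely generated smooth $R$-linear representation of $\GL_2(\Qp)$ is noetherian.
\end{enonce*}

For $\GL_2$ of a finite extension $F$ of $\Qp$, the answer is therefore yes exactly when $p \in R^\times$ or $F=\Qp$ (remark \ref{sharp}). Groups of higher rank are not treated here.

Theorem A does not follow formally from the cases where $p$ is invertible or zero. The danger is an infinitely divisible torsion subrepresentation, and this does occur for locally algebraic representations (remark \ref{alg}). The main step is the following result, which holds for every $F$.

\begin{enonce*}{Theorem B}
If $R$ is a commutative noetherian ring, and if $M$ is a finitely generated smooth $R$-linear representation of $\GL_2(F)$, then $M[p^\infty]$ is finitely generated. In particular, it is killed by a power of $p$.
\end{enonce*}

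It follows that finitely generated representations of $\GL_2(F)$ without $p$-torsion are finitely presented, and that universal unitary completion is exact on finitely generated smooth representations (corollary \ref{cor}).

Our method comes from Berger's proof \cite{Ber} that irreducible modular representations of $\GL_2(\Qp)$ have a central character. He makes a central operator into a variable of the coefficient ring, applies a classification over the resulting function field, and compares the irreducible representations found there with their lattices. We do the same with the Hecke operator modulo $p$, and with the Bernstein center away from $p$. For theorem B, this leads to an irreducible representation $V$ over a discretely valued field. Either $V$ has an invariant lattice, or it is already irreducible over the valuation ring. Berger can choose his valuation so as to exclude the second possibility. Ours is imposed by $p$, and both possibilities occur. The first one is covered by an argument of Vign\'eras \cite{V08}. In the second one, the classification shows that $V$ is a principal series, and we conclude with an inequality for Euler characteristics on the tree (proposition \ref{fold}).

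\section{Diagrams and Schneider-Stuhler's resolution}
\label{diag}

Let $\varpi$ be a uniformizer of $F$, let $q$ be the cardinality of the residue field, and let $G=\GL_2(F)/\varpi^{\ZZ}$.

It is enough to prove theorems A and B for $G$. Indeed, a finitely generated representation $M$ of $\GL_2(F)$ is a module over $R[X^{\pm 1}]$, with $X$ acting by the scalar matrix $\varpi$. Let $R'=R[Y^{\pm 1}]$ with $Y^2=X$. The twist of $M \otimes_{R[X^{\pm 1}]} R' = M \oplus YM$ by $g \mapsto Y^{-\val(\det g)}$ is a finitely generated $R'$-linear representation of $G$. A subrepresentation $N$ of $M$ is finitely generated if and only if $N \oplus YN$ is.

We denote compact induction by $\ind$. A representation is finitely presented if it is the quotient of $(\ind_U^G R)^n$ by a finitely generated subrepresentation, for some $n$ and some compact open subgroup $U$. The same definition applies to $\GL_2(F)$.

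\begin{lemm}\label{fp}
If $M$ is finitely presented, then $\Hom(M,-)$ commutes with filtered colimits. In particular, $\Hom(M,N)[1/p] = \Hom(M,N[1/p])$.
\end{lemm}

\begin{proof}
If $M=\ind_U^G R$, then this is the functor of $U$-invariants, and the claim holds because $U$-orbits are finite. In general, $M$ is the cokernel of a map between finite sums of such representations.
\end{proof}

Let $K=\GL_2(\OO_F)$, let $I$ be the subgroup of matrices that are upper triangular modulo $\varpi$, and let $w=\smat{0&1\\ \varpi&0}$. We have $w^2=1$ in $G$, and $w$ normalizes $I$. Let $J=I \sqcup Iw$, and let $\delta : J/I \to \{\pm 1\}$ be the sign. The sets $G/K$ and $G/J$ are the vertices and the edges of the Bruhat-Tits tree.

As in \cite{P04}, a diagram $D$ consists of a representation $D_0$ of $K$, a representation $D_1$ of $J$, and an $I$-equivariant map $r : D_1 \to D_0$. It is finite if $D_0$ and $D_1$ are finitely generated $R$-modules. Let $H_1(D)$ and $H_0(D)$ be the kernel and cokernel of
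\[ \partial : \ind_J^G (D_1 \otimes \delta) \to \ind_K^G D_0, \qquad \partial [g,x] = [g,r(x)] - [gw,r(wx)]. \]
A short exact sequence of diagrams gives a six-term exact sequence in homology. If $D$ is finite, then $H_0(D)$ is finitely presented. For any representation $M$ of $G$, the constant diagram $(M,M,\mathrm{id})$ has $H_0=M$, since the tree is connected.

\begin{lemm}\label{leaf}
If $r$ is injective, then $H_1(D)=0$, and $D_0 \to H_0(D)$ is injective.
\end{lemm}

\begin{proof}
The support of a nonzero chain $c$ is a finite nonempty set of edges. At least two vertices belong to exactly one of these edges, and $\partial c$ is nonzero at both.
\end{proof}

If $R$ is a field and $D$ is finite, let
\[ \chi(D) = 2 \dim D_0 - (q+1) \dim D_1. \]
The proof of the next result is a linear analogue of Stallings' foldings \cite{S83}. Over a finite field, item (1) is close to the main theorem of \cite{Sh20}.

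\begin{prop}\label{fold}
Let $D$ be a finite diagram.
\begin{enumerate}
\item The representation $H_1(D)$ is finitely generated.
\item If $R$ is a field and $H_0(D)=0$, then $\chi(D) \leq 0$, with equality if and only if $H_1(D)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $S = \ker r$ is nonzero. We define a subdiagram $\Delta$ of $D$.

If $S \cap wS \neq 0$, let $\Delta_1 = S \cap wS$ and $\Delta_0=0$. Then $H_1(\Delta) = \ind_J^G(\Delta_1 \otimes \delta)$ is nonzero, and over a field we have $\chi(\Delta)<0$.

If $S \cap wS = 0$, let $\Delta_1 = S \oplus wS$. Let $\Delta_0$ and $Q$ be the image and kernel of the map $\ind_I^K wS \to D_0$ induced by $r$. We have $\ind_J^G(\Delta_1 \otimes \delta) = \ind_I^G wS$, and $\partial[g,x]=[g,r(x)]$ for $x \in wS$. Hence $\partial$ is obtained by applying $\ind_K^G$ to the surjection $\ind_I^K wS \to \Delta_0$. This gives $H_1(\Delta)=\ind_K^G Q$, and over a field $\chi(\Delta) = -2 \dim Q$.

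In both cases $\Delta_1 \neq 0$, $H_0(\Delta)=0$, and $H_1(\Delta)$ is finitely generated. Over a field, $\chi(\Delta) \leq 0$, with equality if and only if $H_1(\Delta)=0$. We also get $H_0(D)=H_0(D/\Delta)$ and an exact sequence
\[ 0 \to H_1(\Delta) \to H_1(D) \to H_1(D/\Delta) \to 0. \]

Now repeat the construction with $D/\Delta$. Since $D_1$ is a noetherian module, we reach after finitely many steps a quotient $D'$ of $D$ whose map $r$ is injective. By lemma \ref{leaf}, $H_1(D)$ is an iterated extension of the successive $H_1(\Delta)$, which proves (1). If $H_0(D)=0$, then $D'=0$ by the same lemma, so that $\chi(D)$ is the sum of the successive $\chi(\Delta)$. This proves (2).
\end{proof}

We also need two results in characteristic $0$. For $e \geq 1$, let $K_e = 1+\varpi^e \mathrm{M}_2(\OO_F)$. Let $J_e$ be the group generated by $K_e$ and $wK_ew$, which is contained in $I$ and normal in $J$. Let $\HH$ be the Hecke algebra of $(\GL_2(F),K_e)$ over $\QQ$. A $\QQ$-linear representation $V$ is said to be of level $e$ if it is generated by $V^{K_e}$. We then write $D(V)$ for the diagram given by the inclusion of $V^{J_e}$ in $V^{K_e}$.

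\begin{theo}\label{bss}
\begin{enumerate}
\item The representations of $\GL_2(F)$ of level $e$ are stable under subquotients, and $V \mapsto V^{K_e}$ is an equivalence from their category to that of $\HH$-modules. The center of $\HH$ is a finitely generated $\QQ$-algebra, over which $\HH$ is finite.
\item If $V$ is a representation of $G$ of level $e$, then $H_0(D(V))=V$.
\end{enumerate}
\end{theo}

Item (1) is in \S 3 of \cite{B84}, and item (2) is the case of $\GL_2$ of the main theorem of \cite{SS93}. Both are stated there over $\mathbf{C}$, and descend to $\QQ$ by faithful flatness.

\section{Proof of theorem B}
\label{ptb}

Assume for now that $R$ is a noetherian $\ZZ_{(p)}$-algebra, so that $R[1/p]$ is a $\QQ$-algebra. Let $\mathcal{A}(R)$ be the category of $R[1/p]$-linear representations $V$ of $G$ of level $e$, such that $V^{K_e}$ is finitely generated over $R[1/p]$. By theorem \ref{bss}, this category is stable under subquotients and its objects are noetherian.

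A model of $V \in \mathcal{A}(R)$ is a finite $R$-linear subdiagram $W$ of $D(V)$, such that $W[1/p]=D(V)$. Models exist, and we have $H_0(W)[1/p]=V$. Since $H_1(D(V))=0$, the $p$-power torsion of $H_0(W)$ is
\[ \Theta(W) = H_1(D(V)/W). \]
If $W$ and $W'$ are two models, then $p^aW \subset W'$ and $p^aW' \subset W$ for some $a$. Multiplication by $p^{2a}$ on $\Theta(W)$ therefore factors through $\Theta(W')$. We say that $V$ is good if $\Theta(W)$ is killed by a power of $p$ for one model, and hence for all of them.

\begin{lemm}\label{red}
Let $W$ be a model of $V \in \mathcal{A}(R)$.
\begin{enumerate}
\item If $V$ is an extension of two good representations, then $V$ is good.
\item If $R'$ is a flat noetherian $R$-algebra, then $W \otimes_R R'$ is a model of $V \otimes_R R'$, and $\Theta(W \otimes_R R') = \Theta(W) \otimes_R R'$.
\item If $V \otimes_R \widehat{R}_{\mathfrak{q}}$ is good for every associated prime $\mathfrak{q}$ of $W_1/pW_1$, then $V$ is good.
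\end{enumerate}
\end{lemm}

\begin{proof}
Given $0 \to V' \to V \to V'' \to 0$, let $W'=W \cap D(V')$, and let $W''$ be the image of $W$ in $D(V'')$. These are models, and $0 \to \Theta(W') \to \Theta(W) \to \Theta(W'')$ is exact. This proves (1). Item (2) follows from flatness.

The $R$-module $\Theta(W)$ embeds in a direct sum of copies of $W_1[1/p]/W_1$, which has an increasing filtration with quotients $W_1/pW_1$. Its associated primes are therefore among the finitely many associated primes $\mathfrak{q}$ of $W_1/pW_1$. Hence $\Theta(W)$ embeds in $\prod_{\mathfrak{q}} \Theta(W) \otimes_R \widehat{R}_{\mathfrak{q}}$, and (3) follows from (2).
\end{proof}

\begin{prop}\label{dvr}
If $R$ is a complete discrete valuation ring of mixed characteristic $(0,p)$, then every $V \in \mathcal{A}(R)$ is good.
\end{prop}

\begin{proof}
Let $\pi$ be a uniformizer of $R$, and let $E=R[1/p]$. Since $V^{K_e}$ is finite-dimensional, $V$ has finite length. Over an algebraically closed field of characteristic $0$, an irreducible representation of $\GL_2(F)$ is cuspidal, a character, a twist of the Steinberg representation, or a principal series (see chapter 3 of \cite{BH}). By lemma \ref{red}, we may replace $E$ by a finite extension and pass to constituents. We can thus assume that $V$ is absolutely irreducible and of one of these four kinds.

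We use the zigzag construction of \cite{V08}. Starting from a model $W^0$, define an increasing sequence of models by
\[ X^n = W_0^n \cap V^{J_e}, \qquad W_1^{n+1} = X^n + wX^n, \qquad W_0^{n+1} = W_0^n + \textstyle\sum_{k \in K} k W_1^{n+1}. \]
For $x \in X^n$ we have $[1,wx]=[w,x]$ in $H_0(W^{n+1})$, so that the maps $H_0(W^n) \to H_0(W^{n+1})$ are surjective. Let $W^\infty$ be the union of the $W^n$. For $n \leq \infty$, multiplication by $\pi$ and lemma \ref{leaf} give
\begin{equation}\label{tors}
H_0(W^n)[\pi] = H_1(W^n/\pi).
\end{equation}
We have $W_1^\infty = W_0^\infty \cap V^{J_e}$, so that the map $r$ of $W^\infty/\pi$ is injective. Therefore $H_0(W^\infty)$ is torsion-free, and is identified with the submodule $L = \sum_{g \in G} g W_0^0$ of $V$.

Suppose first that $L$ contains no $E$-line. Since $R$ is complete, a submodule of $V^{K_e}$ that contains no line is finitely generated. Hence $W^\infty$ is a model, and $\Theta(W^\infty)=0$.

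Suppose now that $L$ contains a line. Then $\cap_j \pi^j L$ is a nonzero subrepresentation of $V$, so that $L=V$. We claim that $V$ is a principal series. In the other three cases, $V$ is spanned by a $G$-stable $R$-submodule $L'$ containing no line, and $L \subset \pi^{-j}L'$ for some $j$, a contradiction. Indeed, a cuspidal $V$ embeds in the compactly supported functions on $G$, and we take for $L'$ its elements with values in $R$. Characters of $G$ have finite order. The Steinberg representation is spanned by $C^\infty(\mathbf{P}^1(F),R)/R$.

Let $B$ be the upper triangular subgroup, so that $V$ is induced from a character of $B$ and $G=BI \sqcup BIw$. Let $V'$ be the space of functions in $V$ that are supported on $BI$, and let $d=\dim (V')^{K_e}$. We have $V = \ind_I^K V'$ as a representation of $K$, and $V = V' \oplus wV'$. Hence
\[ \dim V^{K_e} = (q+1)d, \qquad \dim V^{J_e} = 2 \dim (V')^{J_e} \leq 2d, \]
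so that $\chi(W^n/\pi) \geq 0$ for all finite $n$.

On the other hand, the colimit of the $H_0(W^n/\pi)$ is $L/\pi L=0$. These representations are finitely generated and the transition maps are surjective, so that $H_0(W^n/\pi)=0$ for some finite $n$. Proposition \ref{fold} now gives $H_1(W^n/\pi)=0$, and $\Theta(W^n)=0$ by \eqref{tors}.
\end{proof}

\begin{prop}\label{good}
If $R$ is a noetherian $\ZZ_{(p)}$-algebra, then every $V \in \mathcal{A}(R)$ is good.
\end{prop}

\begin{proof}
By (3) of lemma \ref{red}, we may assume that $R$ is a complete local ring of residue characteristic $p$. Let $\mathfrak{p}$ be maximal among the annihilators in $R$ of nonzero vectors of $V$. It is a prime ideal that does not contain $p$, and $V[\mathfrak{p}]$ is a nonzero subrepresentation, torsion-free over $R/\mathfrak{p}$. Since $V$ is noetherian, it is a finite iterated extension of such representations. By (1) of lemma \ref{red}, we may assume that $R$ is a domain of characteristic $0$, over which $V$ is torsion-free.

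By Cohen's theorem (theorem 29.4 of \cite{M86}), $R$ is finite over a subring $C[\![x_1,\hdots,x_d]\!]$, where $C$ is a complete discrete valuation ring with uniformizer $p$. A model over $R$ is also a model over this subring, so we may assume that $R=C[\![x_1,\hdots,x_d]\!]$. Let $\OO$ be the localization of $R$ at the prime $pR$. It is a discrete valuation ring, and $R = R[1/p] \cap \OO$.

Let $W$ be a model. Choose a basis of the free $\OO$-module $W_1 \otimes_R \OO$ in which $W_1 \subset R^m$, and let $W_1' = V^{J_e} \cap (W_1 \otimes_R \OO)$. This module is stable under $J$. It is contained in $R[1/p]^m \cap \OO^m = R^m$, and hence finitely generated. Together with $W_0' = W_0 + \sum_{k \in K} kW_1'$, it forms a model. Since $W_1'/pW_1'$ embeds in $(\OO/p\OO)^m$, it has no associated prime other than $pR$. We conclude by (3) of lemma \ref{red} and proposition \ref{dvr}.
\end{proof}

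We can now prove theorem B. Let $R$ be any noetherian ring, and let $M$ be a finitely generated representation of $G$. Tensoring with $\ZZ_{(p)}$ does not change $M[p^\infty]$, so we may assume that $R$ is a $\ZZ_{(p)}$-algebra. Write $M=P/N$ with $P=(\ind_{K_e}^G R)^n$. By theorem \ref{bss}, $P[1/p]$ is noetherian. There is therefore a finitely generated $N_0 \subset N$ such that $N/N_0$ is $p$-power torsion. Then $(P/N_0)[p^\infty]$ surjects onto $M[p^\infty]$, so we may assume that $M$ is finitely presented.

Let $V=M[1/p]$, and let $z_1,\hdots,z_m$ generate the center of $\HH$. By theorem \ref{bss}, they define commuting $R$-linear endomorphisms of the representation $V$. Lemma \ref{fp} gives $\End(V)=\End(M)[1/p]$. For $a$ large, the $p^az_i$ therefore lift to endomorphisms $\zeta_i$ of $M$. Their commutators are killed by a power of $p$, so after increasing $a$ we may assume that the $\zeta_i$ commute.

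This makes $M$ into a representation over $A=R[Z_1,\hdots,Z_m]$, with $Z_i$ acting by $\zeta_i$. It is finitely presented over $A$, being the quotient of $M \otimes_R A$ by the images of the $\zeta_i - Z_i$. Since $\HH$ is finite over its center, we have $V \in \mathcal{A}(A)$. Let $W$ be a model of $V$ over $A$. By lemma \ref{fp} for $A$, there are maps $M \to H_0(W) \to M$ whose composite is a power of $p$. Proposition \ref{good} then implies that $M[p^\infty]=M[p^c]$ for some $c$.

It remains to see that $M[p^c]$ is finitely generated over $R[G]$. The constant diagram $(M,M,\mathrm{id})$ is the filtered union of its finite $R$-linear subdiagrams. By lemma \ref{fp}, $M$ is a direct summand of $H_0(D)$ for one such subdiagram $D$. Multiplication by $p^c$ factors as
\[ H_0(D) \to H_0(p^cD) \to H_0(D). \]
The first map is surjective, and its kernel is a quotient of $H_0(D[p^c])$. The kernel of the second map is a quotient of $H_1(D/p^cD)$. Both kernels are finitely generated, the second by proposition \ref{fold}. Hence $H_0(D)[p^c]$ is finitely generated, and so is its summand $M[p^c]$. Theorem B follows.

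\medskip

We use below the following case of Dat's theorem \cite{D09}: if $p \in R^\times$, then finitely generated representations of $\GL_2(F)$ are noetherian.

Let $E$ be a finite extension of $\Qp$, and let $V$ be a finitely generated $E$-linear representation of $\GL_2(F)$. Its universal unitary completion is $\widehat{V} = (\varprojlim_n M/p^nM)[1/p]$, where $M$ is any finitely generated $\OO_E$-linear subrepresentation that spans $V$ (see \S 1 of \cite{E05}).

\begin{coro}\label{cor}
\begin{enumerate}
\item A finitely generated $R$-linear representation of $\GL_2(F)$ without $p$-torsion is finitely presented.
\item The functor $V \mapsto \widehat{V}$ is exact on finitely generated smooth $E$-linear representations of $\GL_2(F)$.
\end{enumerate}
\end{coro}

\begin{proof}
For (1), write the representation as $P/N$ with $P=(\ind_U^{\GL_2(F)} R)^n$. By Dat's theorem, there is a finitely generated $N_0 \subset N$ with $N/N_0 = (P/N_0)[p^\infty]$. This quotient is finitely generated by theorem B.

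For (2), let $0 \to V' \to V \to V'' \to 0$ be exact, and let $M''$ be the image of $M$ in $V''$. Since $M''$ is torsion-free, the sequence $0 \to M \cap V' \to M \to M'' \to 0$ stays exact after completion. Let $M' \subset M \cap V'$ be finitely generated and span $V'$. Then $(M \cap V')/M' = (M/M')[p^\infty]$ is killed by a power of $p$, so that $M \cap V'$ also computes $\widehat{V'}$.
\end{proof}

\begin{rema}\label{alg}
Smoothness is essential. Let $F=\Qp$, let $V=\mathfrak{sl}_2(\Qp)$ be the adjoint representation, and use the constant diagram in place of $D(V)$. Since $V$ is irreducible and has no invariant lattice, the zigzag construction gives a diagram of lattices $W$ with $H_0(W/p)=0$. This time $\chi(W/p)=3(1-p)<0$, so that $H_1(W/p) \neq 0$ by proposition \ref{fold}. The $\Zp[G]$-module $H_0(W)$ is therefore finitely generated and $p$-divisible, with nonzero torsion. It is not noetherian, although it is zero modulo $p$ and irreducible after inverting $p$.
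\end{rema}

\section{Proof of theorem A}
\label{pta}

We now take $F=\Qp$. The irreducible $\Fp$-linear representations of $K$ are the weights $\sigma = \Sym^s \Fp^2 \otimes \det^m$, with $0 \leq s \leq p-1$. The endomorphism ring of $\ind_K^G \sigma$ is a polynomial ring $\Fp[T]$ in the usual Hecke operator, and $\ind_K^G \sigma$ is flat over it \cite{BL94}. If $A$ is an $\Fp[T]$-algebra, let
\[ M(\sigma,A) = (\ind_K^G \sigma) \otimes_{\Fp[T]} A. \]
Let $\omega$ be the character of $\Qp^\times$ which is reduction modulo $p$ on $\Zp^\times$ and has $\omega(p)=1$. Let $\mu_\lambda$ be the unramified character sending $p$ to $\lambda$.

\begin{theo}\label{blb}
Let $E$ be an algebraically closed field of characteristic $p$, made into an $\Fp[T]$-algebra by $T \mapsto \lambda$.
\begin{enumerate}
\item The representation $M(\sigma,E)$ is irreducible, unless $\lambda = \pm 1$ and $s \in \{0,p-1\}$. In that case, $M(\sigma,\Fp)$ is an extension of two absolutely irreducible representations.
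\item If $\lambda \notin \{0,\pm 1\}$, then $M(\sigma,E) \simeq \ind_B^G(\omega^m\mu_{1/\lambda} \otimes \omega^{m+s}\mu_\lambda)$.
\end{enumerate}
\end{theo}

This is due to Barthel and Livn\'e \cite{BL94,BL95} for $\lambda \neq 0$, and to Breuil \cite{Br03} for $\lambda=0$.

\begin{lemm}\label{hecke}
In the situation of theorem \ref{blb}, if $\lambda \notin \Fp$ and $\tau$ is a weight, then every $G$-equivariant map $\phi : \ind_K^G \tau \to M(\sigma,E)$ satisfies $\phi \circ T = \lambda \phi$.
\end{lemm}

\begin{proof}
By Frobenius reciprocity, these maps form the $E$-vector space $\Hom_{B \cap K}(\tau,\omega^m \otimes \omega^{m+s})$. It has dimension at most $1$, and is zero unless $\tau = \Sym^{s'} \Fp^2 \otimes \det^m$ with $s' \equiv s \bmod p-1$. In that case $M(\tau,E) \simeq M(\sigma,E)$ by (2) of theorem \ref{blb}, so that $\phi$ is a multiple of the natural map to $M(\tau,E)$.
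\end{proof}

The following proposition extends the result of \cite{DEG} recalled in the introduction.

\begin{prop}\label{modp}
If $p$ is nilpotent in $R$, then every finitely generated $R$-linear representation of $G$ is noetherian.
\end{prop}

\begin{proof}
Filtering by powers of $p$, we may assume that $pR=0$. The representation $\ind_{K_e}^G R$ has a finite filtration whose quotients are of the form $(\ind_K^G \sigma) \otimes_{\Fp} R = M(\sigma,R[T])$. It is therefore enough to show that $M(\sigma,A)$ is a noetherian $R[G]$-module for every quotient ring $A$ of $R[T]$.

By noetherian induction, we may assume that this holds for all proper quotients of $A$. Write $M=M(\sigma,A)$. It is finitely generated over $R[G]$, and $M/aM$ is noetherian for every nonzero $a \in A$. If $ab=0$ with $a$ and $b$ nonzero, then $aM$ is a quotient of $M/bM$, so that $M$ is noetherian. We can thus assume that $A$ is a domain. Let $E$ be its fraction field, and let $\lambda \in A$ be the image of $T$.

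If $M(\sigma,E)$ is absolutely irreducible, let $M'=M$. Otherwise, $M$ is an extension of two representations $\rho \otimes_{\Fp} A$ with $\rho$ absolutely irreducible, and we let $M'$ be either of them. In all cases, $M'$ is finitely generated over $R[G]$ and torsion-free over $A$, the representation $M' \otimes_A E$ is irreducible, and $M'/aM'$ is noetherian for $a \neq 0$. We show that $M'$ is noetherian.

Let $N$ be a nonzero $R[G]$-submodule of $M'$. It contains a nonzero $A[G]$-submodule $N'$. Indeed, if $\lambda \in \Fp$ we can take $N'=N$. If not, then $N$ contains a weight $\tau$, and the $R$-span of the image of $\ind_K^G \tau \to N$ is stable under $\lambda$ by lemma \ref{hecke}. By irreducibility we have $N' \otimes_A E = M' \otimes_A E$, so that $N$ contains $aM'$ for some $a \neq 0$. Both $aM'$ and $N/aM'$ are finitely generated over $R[G]$, and hence so is $N$.
\end{proof}

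Now let $R$ be any noetherian ring, let $M$ be a finitely generated representation of $G$, and let $N$ be a subrepresentation. By Dat's theorem, there is a finitely generated $N_0 \subset N$ such that $N/N_0 \subset (M/N_0)[p^\infty]$. By theorem B, the latter representation is finitely generated and killed by a power of $p$. It is noetherian by proposition \ref{modp}, so that $N$ is finitely generated. This proves theorem A.

\begin{rema}\label{sharp}
Let $F$ be a proper finite extension of $\Qp$, and suppose that $p \notin R^\times$. If theorem A held for $\GL_2(F)$ over $R$, then it would hold over a residue field of characteristic $p$, hence over $\Fp$, and hence over every finite field. By \cite{HKV}, $\GL_2(F)$ has an irreducible admissible supersingular representation over $\Fp$. It is absolutely irreducible over its ring of endomorphisms, which is a finite field. We would obtain a finitely presented supersingular representation over $\overline{\mathbf{F}}_p$ with a central character, and by \cite{W21} there is none.
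\end{rema}

\end{document}
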